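\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\title[Sieve Weights, Primes and Bilinear Sums]{Sieve Weights and Primes in $\Gamma\backslash PSL_2(\mathbb{R})$: Bilinear Sums up to the Exponent $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a power saving for bilinear sums $\sum\alpha_m\beta_nf(\xi h(mn))$ along horocycles in the range $T^\eps\le m\le T^{1/3-\eps}$, $mn\le T$. It holds for every cocompact lattice in $PSL_2(\mathbb{R})$, and for all other lattices unless the geodesic of $\xi$ is deep in a cusp at time $\log T$. As a result, Streck's theorem on equidistribution along the sieve weight $\Lambda_R^2/\log R$, $R=T^\theta$, extends from a small $\theta$ depending on the spectral gap to all $\theta<1/3$, and limit measures at prime times are at most $1+\log2$ times the Haar measure. With no condition on cusp excursions we obtain the range $\theta<1/7$. The key step is a lower bound for the information needed to predict a horocycle orbit along a short, sparse progression.
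\end{abstract}
\maketitle

\section{Introduction}
\subsubsection*{General Introduction}
Let $\Gamma$ be a lattice in $G=PSL_2(\mathbb{R})$, let $\mu_X$ be the Haar probability measure on $X=\Gamma\backslash G$, and put
\[
h(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
If $\xi\in X$ is not periodic under $h$, the points $\xi h(n)$ equidistribute \cite{DS}. A conjecture of Margulis \cite{Ma} predicts the same when $n$ is restricted to the primes. One can approach the primes through the weight
\[
\nu(n)=\frac{\Lambda_R(n)^2}{\log R},\qquad\Lambda_R(n)=\sum_{d\mid n,\ d<R}\mu(d)\log\frac Rd,\qquad R=T^\theta,
\]
which resembles them more closely on $[1,T]$ as $\theta$ grows.

Fix $p_0\in X$ and define
\[
\hgt(z)=\exp d_X(z,p_0),\qquad r=\frac{T}{\hgt(\xi a(T))}.
\]
If $X$ is compact, $r\asymp T$. For any non-periodic $\xi$ we have $r\to\infty$, and $r\asymp T$ along some sequence of times. Let $\|f\|$ be the supremum of $|f|$ and its left-invariant derivatives of order at most four.

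Streck \cite{St} proved that $\xi h(n)$ equidistributes along $\nu$, with error $r^{-\theta}+\log\log R/\log R$, if $\theta\le\beta/40$. Here $\beta<1/6$ depends on the spectral gap of $\Gamma$. Our main result gives ranges that do not depend on the gap.

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice, $0<\theta<1/3$, $\eps>0$ and $R=T^\theta\ge2$. Let $\xi\in X$, and assume one of the following:
\[
\text{\rm(i) $X$ is compact;}\qquad\text{\rm(ii) }r\ge T^{3\theta+\eps};\qquad\text{\rm(iii) }\theta<1/7.
\]
Then for $\|f\|\le1$,
\[
\Big|\frac1T\sum_{n\le T}f(\xi h(n))\nu(n)-\int f\,d\mu_X\Big|\ll r^{-\delta}+\frac1{\log R},
\]
where $\delta>0$ and the implied constant depend only on $\Gamma$, $\theta$ and $\eps$.
\end{theorem}

The term $1/\log R$ comes only from the total mass of $\nu$. Cases (i) and (ii) rest on the following estimate.

\begin{theorem}\label{bilinear}
For every lattice $\Gamma$ and $\eps>0$ there is $\delta>0$ such that
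\[
\sum_{T^\eps\le m\le r^{1/3}T^{-\eps}}\ \sum_{n\le T/m}\alpha_m\beta_nf(\xi h(mn))\ll_{\Gamma,\eps}T^{1-\delta}
\]
whenever $\xi\in X$, $|\alpha_m|,|\beta_n|\le1$, $\|f\|\le1$ and $\int f\,d\mu_X=0$.
\end{theorem}

It also gives equidistribution along the integers with no prime factor below $r^{1/3}T^{-\eps}$ (Proposition \ref{mult}). For the primes this leads to a constant smaller than the parity barrier $2$ of upper bound sieves.

\begin{corollary}\label{primes}
Let $\xi$ be non-periodic, $f\ge0$ and $\|f\|<\infty$. Along any sequence $T\to\infty$ with $\log r/\log T\to1$,
\[
\limsup\frac1{\pi(T)}\sum_{p\le T}f(\xi h(p))\le(1+\log2)\int f\,d\mu_X.
\]
Along arbitrary sequences the same holds with the constant $7$. In particular, if $X$ is compact, every limit measure at prime times is at most $(1+\log2)\mu_X$. For every lattice, the closure of $\{\xi h(p)\}$ has measure at least $1/(1+\log2)>0.59$.
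\end{corollary}

We do not prove the conjecture of Margulis, nor the density of $\{\xi h(p)\}$. The sieve of Duke, Friedlander and Iwaniec \cite{DFI} asks for bilinear sums up to the exponent $1/3$ and linear sums up to the exponent $1/2$. We reach the first exponent but not the second. The term $\log2$ counts products of two primes above $T^{1/3}$, which we cannot separate from the primes. We also do not know whether (ii) can be dropped for $1/7\le\theta<1/3$, and we do not compute $\delta$.

\subsubsection*{Relation to Previous Papers}
Sarnak and Ubis \cite{SU} proved the inequality of Corollary \ref{primes} for $PSL_2(\mathbb{Z})$ with the constant $10$. For the special Hecke orbits they obtained the constant $9/5$, and a lower bound, under the Ramanujan and Selberg conjectures. Streck \cite{St} treated all lattices, with the constant $40/\beta$. His proof uses linear sums, which were estimated by Venkatesh \cite{Ve} and Zheng \cite{Zh}. Exponents independent of the spectral gap for such sums are due to Tanis and Vishe \cite{TV} and to Flaminio, Forni and Tanis \cite{FFT}.

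Bourgain, Sarnak and Ziegler \cite{BSZ} obtained qualitative cancellation in bilinear sums from Ratner's classification of joinings. Forni, Kanigowski and Radziwi\l\l{} \cite{FKR} made this quantitative for cocompact arithmetic lattices and the modular group, using \cite{LMW}. They deduced equidistribution along products of two primes; their bilinear range has a small positive exponent. Kanigowski and Radziwi\l\l{} \cite{KR} proved density at prime times in the modular case under the Hardy--Littlewood conjecture. Our proof uses neither joinings nor arithmeticity.

\subsubsection*{Strategy}
Suppose the bilinear sum with $m\asymp M$ has no cancellation, and let $L$ be a small power of $T$. Then a block of $L$ consecutive coefficients $\beta_n$ correlates with $f$ along about $M$ different progressions, each with step about $M$. Up to small errors, $X$ contains $(ML)^3$ such progressions. If $(ML)^3<r$, those which occur in the sum are typical for $\mu_X$. So about $M^2L^3$ blocks suffice to predict $f$ weakly along a typical progression. We make this precise with the decoupling theorem of Bourgain and Demeter \cite{BD}.

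We then show that any such prediction needs at least $M^{7/3-o(1)}$ blocks. By comparing progressions with slightly different steps, we turn a weak prediction of $f$ into knowledge of the sampled points themselves, at little cost. This combines Ratner's shearing \cite{Ra} with the idea of pinning a few symbols of a codeword, known from list decoding \cite{STV} and statistical inference \cite{Mo}. Finally, an entropy inequality shows that the sampled points take at least $M^{7/3-o(1)}$ positions. Its basic mechanism is that of the subcritical multislicing estimates of B\'enard and He \cite{BH}. The gain $7/3$ comes from perturbations that fix two of the points.

\subsubsection*{Structure of this paper}
Chapter 2 contains the sieve arguments and deduces Corollary \ref{primes} from the two theorems. Chapter 3 collects facts about $X$. Chapters 4 and 5 prove the decoupling and entropy estimates, and Chapter 6 the bound for predictions. Theorem \ref{bilinear} is proved in Chapter 7 and Theorem \ref{main} in Chapter 8.

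\subsubsection*{Notation}
We write $e(t)=e^{2\pi it}$ and $[N]=\{0,\dots,N-1\}$. Lengths such as $T^\lambda$ are rounded down to integers. Finite sets and bounded intervals carry the uniform probability measure, $X$ carries $\mu_X$, and $\E$ denotes averages. Implied constants may depend on $\Gamma$ and on all fixed exponents. We may and do take $f$ real.

\section{Properties of the Sieve Weights}
Let $u_{s,s'}$ be the multiplicative function supported on squarefree numbers with $u_{s,s'}(p)=(1-p^{-s})(1-p^{-s'})-1$. By Perron's formula, $\nu=1*\lambda_R$ with
\begin{equation}\label{perron}
\lambda_R(d)=\frac1{(2\pi i)^2\log R}\iint u_{s,s'}(d)R^{s+s'}\frac{ds\,ds'}{(ss')^2},
\end{equation}
where $\Re s=\Re s'=1/\log R$. The function $\lambda_R$ is supported on $d\le R^2$ with all prime factors below $R$. Graham \cite{Gr} proved that
\begin{equation}\label{graham}
\frac1T\sum_{n\le T}\nu(n)=1+O\Big(\frac1{\log R}\Big).
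\end{equation}

\begin{lemma}\label{nuhat}
For every $\eps>0$,
\[
\nu(n)=\sum_{q\le R^2}\hat\nu(q)\sum_{\substack{b\bmod q\\(b,q)=1}}e(bn/q)\qquad\text{with }\hat\nu(q)\ll q^{\eps-1}.
\]
Moreover $\sum_{n\in I}\nu(n)\ll|I|+R^{2+\eps}$ for every interval $I$.
\end{lemma}
\begin{proof}
The expansion holds with $\hat\nu(q)=\sum_{q\mid d}\lambda_R(d)/d$. Comparing Euler products,
\[
\sum_{q\mid d}\frac{u_{s,s'}(d)}d\ll q^{\eps-1}\Big|\frac{\zeta(1+s+s')}{\zeta(1+s)\zeta(1+s')}\Big|.
\]
Insert this in \eqref{perron}. Apart from the factor $q^{\eps-1}$, the integral over $|s|,|s'|\le2$ is $\ll\iint|ss'(s+s')|^{-1}|ds\,ds'|\ll\log R$. The rest is $O(\log R)$ by the classical bounds for $\zeta^{\pm1}$ on $\Re s\ge1$. The sum over $I$ equals $|I|\hat\nu(1)+O(\sum_d|\lambda_R(d)|)$.
\end{proof}

The next proposition follows from Theorem \ref{bilinear} by Vinogradov's method.

\begin{prop}\label{mult}
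Let $2\le z\le r^{1/3}T^{-\eps}$. Let $u$ be multiplicative and supported on squarefree numbers, with $|u(p)|\le3$ and $u(p)=0$ for $p>z$. If $\|f\|\le1$ and $\int f\,d\mu_X=0$, then
\[
\sum_{n\le T}(1*u)(n)f(\xi h(n))\ll T^{1-\delta},\qquad\delta=\delta(\Gamma,\eps)>0.
\]
\end{prop}
\begin{proof}
The sum is $\sum_du(d)\sum_{k\le T/d}f(\xi h(dk))$, and $r\ge T^{3\eps}$. Put $\eps'=c_0\eps/3$, with $c_0$ as in \eqref{linear} below. By \eqref{linear}, the terms $d\le T^{\eps'}$ contribute $O(T^{1+\eps'}r^{-c_0})$, which is acceptable.

Write every other $d$ as $md'$, where $m$ is obtained by multiplying the prime factors of $d$ in decreasing order until the product exceeds $T^{\eps'}$. If $P^\pm$ denote the largest and the least prime factor, the conditions on $m$ and $d'$ are
\[
m/P^-(m)\le T^{\eps'}<m,\qquad P^+(d')<P^-(m).
\]
The first gives $m\le\max(z,T^{2\eps'})\le r^{1/3}T^{-\eps'}$. The indicator of the second is $\int_0^1e(x(P^-(m)-P^+(d')))\sum_{1\le j\le T}e(-jx)\,dx$, which separates the variables at the cost of a factor $O(\log T)$. Now apply Theorem \ref{bilinear} with $n=d'k$. The coefficients are $T^{o(1)}$ by the divisor bound.
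\end{proof}

\begin{proof}[Proof of Corollary \ref{primes}]
Let $z=T^\vartheta$ with $\vartheta<1/3$, and take $u(p)=-1$ for $p\le z$. Then $1*u$ is the indicator of the integers with no prime factor up to $z$. By Buchstab's theorem their number up to $T$ is $(C_\vartheta+o(1))\pi(T)$, where $C_\vartheta\to1+\log2$ as $\vartheta\to1/3$. They include all primes above $z$. So Proposition \ref{mult}, applied to $f-\int f\,d\mu_X$, gives the first claim. The second follows from Theorem \ref{main}(iii), since $\nu(p)=\theta\log T$ for $p>R$. For the last claim, use a sequence with $r\asymp T$ and let $f$ majorize the closure.
\end{proof}

\section{Basics of the Dynamics}
We use a left-invariant Riemannian metric on $G$ that induces the hyperbolic metric, and write $B_\varrho$ for the ball of radius $\varrho$ about the identity. Let $\Gamma_z\subset G$ be the stabilizer of $z\in X$. The following facts are standard. The set $\{\hgt>Y\}$ has measure $O(1/Y)$. The injectivity radius at $z$ is $\gg1/\hgt(z)$. The elements of $\Gamma_z$ in a given bounded set are unipotent once $\hgt(z)$ is big enough. Finally \cite[\S2.6]{Iw},
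\begin{equation}\label{count}
\#\{\gamma\in\Gamma_z:\|\gamma\|\le Q\}\ll Q^2+Q\hgt(z)\qquad(Q\ge1).
\end{equation}

There is $c_0=c_0(\Gamma)\in(0,1)$ such that for $\|f\|\le1$ with $\int f\,d\mu_X=0$, all $\xi$, all real $x$ and $1\le d\le T$,
\begin{align}
\frac1T\int_0^Tf(\xi h(t))e(xt)\,dt&\ll r^{-c_0},\label{twisted}\\
\frac dT\sum_{k\le T/d}f(\xi h(dk))&\ll d^{1/2}r^{-c_0}.\label{linear}
\end{align}
The case $x=0$ is due to Burger \cite{Bu} and Str\"ombergsson \cite{Str}. For the rest see \cite[\S3]{Ve} and \cite[Theorem 1.2 and \S5]{Zh}.

Let $E_+$ and $E_-$ be the upper and lower elementary nilpotent matrices, and $E_0=\operatorname{diag}(\frac12,-\frac12)$. Then
\begin{equation}\label{ad}
h(-t)E_0h(t)=E_0+tE_+,\qquad h(-t)E_-h(t)=E_--2tE_0-t^2E_+.
\end{equation}
We identify $\chi\in\mathfrak{sl}_2(\mathbb{R})$ with the quadratic polynomial $\chi(t)$ given by the upper right entry of $h(-t)\chi h(t)$. The diagonal entries of this matrix are $\pm\chi'(t)/2$.

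For $H\ge1$ put $\B(H)=a(H)B_{1/H}a(H)^{-1}$. The sets $z\B(H)$ are the \emph{Bowen balls} for time $H$. The set $\B(H)$ has volume $\asymp H^{-3}$. Its elements have upper right entry $O(1)$, diagonal entries $1+O(1/H)$ and lower left entry $O(H^{-2})$. Any set of this shape, for example $h(-t)\B(H)h(t)$ with $t\ll H$, is covered by $O(1)$ left translates of $\B(H)$. For a bounded Lipschitz function $g$ on $X$ put
\[
|\nabla_Hg|=|E_+g|+H^{-1}|E_0g|+H^{-2}|E_-g|,\qquad\|g\|_H=\big\||g|+|\nabla_Hg|\big\|_{L^6(X)}.
\]

Fix a real even Schwartz function $\phi$ such that $\hat\phi$ is $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
\[
\Pi_\Xi g(z)=\int g(zh(t/\Xi))\phi(t)\,dt.
\]
Then $|g-\Pi_\Xi g|\ll\Xi^{-1}\sup|E_+g|$. At the other end of the spectrum, the function $\mathcal{D}_Q(z)=\sup_{\|g\|\le1}|\Pi_{1/Q}g(z)-\int g\,d\mu_X|$ satisfies
\begin{equation}\label{low}
\int\mathcal{D}_Q\,d\mu_X\ll Q^{-c_0/2}.
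\end{equation}
Indeed, replacing $g$ by its average over $h([0,\sqrt Q])$ changes $\Pi_{1/Q}g$ by $O(Q^{-1/2})$. Now use \eqref{twisted} and the integrability of $\hgt^{c_0}$.

\section{Decoupling along Horocycles}
We use the cone decoupling theorem \cite[Theorem 1.2]{BD}. If the Fourier transform of $F$ is supported in the $\varrho^2$-neighbourhood of a truncated light cone in $\mathbb{R}^3$, and $F_\sigma$ are its pieces on sectors of aperture $\varrho$, then $\|F\|_{L^6}\ll_\eps\varrho^{-\eps}(\sum_\sigma\|F_\sigma\|_{L^6}^2)^{1/2}$.

\begin{prop}\label{dec}
Let $g_j$, $j\in[J]$, be bounded Lipschitz functions such that each $t\mapsto g_j(zh(t))$ has spectrum in $\pm[\frac12,2]$. Then for $H\ge1$,
\[
\Big\|\sum_jg_j(\,\cdot\,h(jH))\Big\|_{JH}\ll_\eps J^\eps\Big(\sum_j\|g_j\|_H^2\Big)^{1/2}.
\]
\end{prop}
\begin{proof}
First suppose $H\ge J^3$. On $\mathbb{R}^3$ put $D_j=\partial_2-j\partial_1$ and $D_j'=\partial_3+2j\partial_2-j^2\partial_1$. Let $\|F\|_{(j)}$ be the sum of the $L^6$ norms of $F$, $D_jF$ and $D_j'F$. We claim that if each $\hat F_j(v)$ is supported in $\frac14\le|v_1|\le3$, then
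\begin{equation}\label{euclid}
\Big\|\sum_jF_j\Big\|_{L^6}\ll J^\eps\Big(\sum_j\|F_j\|_{(j)}^2\Big)^{1/2}.
\end{equation}
The multiplier $\hat\phi((v_2-jv_1)/\Lambda)\hat\phi((v_3+2jv_2-j^2v_1)/\Lambda^2)$ changes $F_j$ by $O(\|F_j\|_{(j)}/\Lambda)$ in $L^6$. Taking differences over $\Lambda=1,2,4,\dots$ gives $F_j=\sum_\Lambda F_{j,\Lambda}$ with $\|F_{j,\Lambda}\|_{L^6}\ll\|F_j\|_{(j)}/\Lambda$. On the support of $\hat F_{j,\Lambda}$ we have $v_2/v_1=j+O(\Lambda)$ and $v_1v_3+v_2^2=O(\Lambda^2)$. In the coordinates $(v_1,v_2/J,v_3/J^2)$ we may decouple with $\varrho\asymp\Lambda/J$. Each support meets $O(1)$ sectors, and each sector meets $O(\Lambda)$ supports. Hence $\sum_jF_{j,\Lambda}$ satisfies \eqref{euclid} with an extra factor $\Lambda^{-1/2}$. For $\Lambda\gg J$ the triangle inequality gives the same. This proves \eqref{euclid}.

Fix a Schwartz function $W\ne0$ on $\mathbb{R}^3$, compactly supported in the last two variables and with spectrum in $[-\frac14,\frac14]$ in the first. For $z\in X$ apply \eqref{euclid} to
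\[
F_j(x)=W(x_1/J^2,x_2/J,x_3)\,g_j\big(z\exp(x_3E_-/H^2)\exp(x_2E_0/H)h(t)\big),
\]
where $t=x_1+jH$. By \eqref{ad}, $\partial_1,\partial_2,\partial_3$ act on $g_j$ as
\[
E_+,\qquad(E_0+tE_+)/H,\qquad e^{x_2/H}(E_--2tE_0-t^2E_+)/H^2.
\]
So $D_j$ and $D_j'$ act as combinations of $E_+$, $E_0/H$ and $E_-/H^2$ with coefficients $O((1+|x_1|/J^2)^2)$. It follows that $\int_X\|F_j\|_{(j)}^6\,dz\ll J^3\|g_j\|_H^6$. Also, $\int_X\|\sum F_j\|_{L^6}^6\,dz$ is a constant multiple of $J^3\|\sum g_j(\cdot\,h(jH))\|_{L^6}^6$. Minkowski's inequality now gives the required bound for the $L^6$ norm of the sum.

Next apply $E_+$, $E_0/(JH)$ or $E_-/(JH)^2$ to the sum and use \eqref{ad}. The terms containing $E_+$ have the form $E_+\sum c_jg_j(\cdot\,h(jH))$ with $|c_j|\le1$. They are controlled by Bernstein's inequality and the bound just proved. The other terms have norm $O(J^{-1}\sum\|g_j\|_H)$. This settles the case $H\ge J^3$.

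In general, fix $K$ so big that the constant obtained above for $J=K$ is at most $K^{2\eps}$. Group the terms into blocks of $K$ and iterate, replacing $H$ by $KH$ each time. The spectral condition is preserved. In the first three rounds use the triangle inequality, at the cost of a constant. The total loss is $O_\eps(J^{2\eps})$.
\end{proof}

We say that points $z_i$ have \emph{overlap} at most $\mathfrak m$ at radius $\varrho$ if each point of $X$ has at most $\mathfrak m$ representations $z_ib$ with $b\in B_\varrho$.

\begin{corollary}\label{moment}
Let $1\le M\le H$ and $\Xi MN\ge(1+\Xi)H$. Suppose the points $y_ia(MN)$ have overlap at most $\mathfrak m$ at radius $1/(\Xi MN)$. Then for bounded Lipschitz functions $g_n$,
\[
\sum_i\big|\E_{n\in[N]}(\Pi_\Xi-\Pi_{\Xi/2})g_n(y_ih(Mn))\big|^6\ll_\eps N^\eps\mathfrak m(1+\Xi)^3H^3\max_n\|g_n\|_H^6.
\]
\end{corollary}
\begin{proof}
Put $H'=(1+\Xi)H$, $V=\Xi MN$ and $g_n'=((\Pi_\Xi-\Pi_{\Xi/2})g_n)(\cdot\,a(\Xi))$. These functions have spectrum in $\pm[\frac12,2]$. By \eqref{ad}, integrating the terms with $E_+$ by parts, $\|g_n'\|_{H'}\ll\|g_n\|_H$. Let $g=\E_ng_n'(\cdot\,h(\Xi Mn))$. Split it into $J\asymp V/H'$ blocks of duration $H'$. Proposition \ref{dec} gives $\|g\|_V\ll J^{\eps-1/2}\max\|g_n\|_H$. The sum to be bounded is $\sum_i|g(y_ia(1/\Xi))|^6$. In dimension three, $W^{1,6}$ embeds in $L^\infty$. Applied on each Bowen ball for time $V$, this bounds the sum by $O(\mathfrak mV^3\|g\|_V^6)$.
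\end{proof}

\begin{lemma}\label{window}
Let $A$ exceed a suitable constant, let $Q$ be a power of $2$ with $A^2\le Q\le K^{1/2}$, and let $d\in[1,2]$. There is a set $\mathcal{E}\subset X$ of measure $O(AQ^{-c_0/2})$ with the following property. If $\|g_s\|\le A$ and $\int g_s\,d\mu_X\le\frac18$ for all $s\in[K]$, then
\[
\{z\notin\mathcal{E}:\E_sg_s(zh(ds))\ge\tfrac12\}
\]
is covered by $O_\eps(K^\eps Q^{10})$ Bowen balls for time $K$.
\end{lemma}
\begin{proof}
Let $\mathcal{E}$ be the set where $\E_s\mathcal{D}_Q(zh(ds))>1/(8A)$ or $\hgt(za(K))>Q$. Its measure is bounded by \eqref{low}. In the displayed set choose a maximal family $y_i$ for which the $y_ia(K)$ are $1/K$-separated. For each $i$ we have $\E_s(\Pi_Q-\Pi_{1/Q})g_s(y_ih(ds))\ge\frac18$, so one of the dyadic pieces is $\gg1/\log Q$. The points $y_ia(dK)$ have overlap $O(Q^3)$ at radius $Q/K$. Corollary \ref{moment} with $M=d$ and $H=2$ bounds their number by $O(K^\eps Q^6A^6\log^7Q)$.
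\end{proof}

\section{Entropy of Sampled Orbits}
The following conventions hold in Chapters 5 to 7. The parameter $T$ runs through a sequence tending to infinity. Functions, sets and lengths may depend on $T$, while $\Gamma$ and all exponents are fixed. Limits and asymptotic statements are taken along a fixed non-principal ultrafilter. We write $A\lesssim B$ for $A\le T^{o(1)}B$. A non-negative quantity is \emph{large} if it is $\gtrsim1$. Otherwise it is at most $T^{-c}$ for some $c>0$, and is called \emph{negligible}. Sets are large or negligible according to their measure. By the usual diagonal argument, a construction that is possible with loss $T^c$ for every fixed $c>0$ is possible with loss $T^{o(1)}$. In particular, the least exponents defined below exist.

Fix $0<w<1/10$ and an even $k\ge8/w$. Let $t_1,\dots,t_k\in[0,1]$ have large pairwise distances. For $(y,u)\in X\times[1,2]$ put
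\[
z^\tau(y,u)=\big(yh(t_i)a(uT^{-\tau})\big)_{i\le k}\in X^k.
\]
Let $\cH(p,\tau)$ be the least $e$ such that the image under $z^\tau$ of some large set is covered by $\lesssim T^e$ balls of radius $T^{-p}$.

\begin{prop}\label{entropy}
If $3w\le\tau\le1$, then $\cH(w,\tau)\ge\frac73(\tau-3w)$.
\end{prop}

This follows from a one-step inequality.

\begin{lemma}\label{step}
Let $b=1-2/k$, $\delta>0$, $p\ge3\delta$ and $\tau\ge p+\delta$. Then
\[
3\cH(p,\tau+\delta)\ge(3-2b)\cH(p-\delta,\tau)+b\cH(p,\tau)+b\cH(p+\delta,\tau)+7\delta.
\]
\end{lemma}
\begin{proof}
For $W\in\mathfrak{sl}_2(\mathbb{R})$ let $F_W(y,u)=(y\exp(uT^{-\tau}W),u)$. This map preserves the measure, and for bounded $W$ it acts by
\begin{equation}\label{shear}
z_i^\tau\longmapsto z_i^\tau\,h(W(t_i))\exp(O(T^{-\tau})).
\end{equation}
Let $\cA$ be a large set that realizes $e=\cH(p,\tau+\delta)$. Divide the indices into $k/2$ pairs $I=\{i,i'\}$, and put $W_I(t)=(t-t_i)(t-t_{i'})$.

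By H\"older's inequality, $\bigcap_{j=1}^3F_{c_jW_I}^{-1}\cA$ is large on average over $c_1,c_2,c_3\in[0,1]$. So it is large for some $c_j$ with large pairwise distances, and after a translation $c_1=0$. Repeat this for each pair in turn. We obtain a large set $\cA'$, and three numbers $c_j$ for each $I$, with $F_{c_jW_I}\cA'\subset\cA$. Remove from $\cA'$ the negligible set on which some $\hgt(z_i^\tau)$ exceeds $T^\delta$. Let $\Ent$ be Shannon entropy for the uniform measure on $\cA'$, divided by $\log T$, in the limit.

Let $z^0$ be the point nearest to $z^\tau$ in a maximal $T^{\delta-p}$-separated subset of $X^k$. Then $z_i^\tau=z_i^0\exp(T^{\delta-p}\chi_i)$ with unique bounded polynomials $\chi_i$. In these coordinates multiplication agrees with addition up to $O(T^{-2\delta})$. Write $[\,\cdot\,]_1$ and $[\,\cdot\,]_2$ for rounding to precision $T^{-\delta}$ and $T^{-2\delta}$. Set
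\[
H_0=\Ent(z^0),\qquad H_1=\Ent(z^0,[\chi]_1),\qquad H_2=\Ent(z^0,[\chi]_2).
\]
For each $c>0$, a variable of entropy $H_j$ takes one of $T^{H_j+c}$ values with probability $\gg_c1$. Hence
\begin{equation}\label{Hj}
H_j\ge\cH(p+(j-1)\delta,\tau)\qquad(j=0,1,2).
\end{equation}

\emph{Three smooth coordinates.} Fix a pair, say $I=\{1,2\}$. Put $U=(\chi_1(0),\chi_2(0))$ and $V=(U,\chi_1'(0))$. We claim that
\begin{equation}\label{smooth}
\Ent([V]_1\mid z^0)\ge3\delta,\qquad\Ent([U]_2\mid z^0,[\chi]_1)\ge2\delta.
\end{equation}
Let $q=p-\delta$. For $x\in[0,T^{-q}]^3$, apply $F_W$ with $W(t)=x_1+x_2t$, and then multiply $u$ by $e^{x_3}$. This preserves $\mu_X\times du/u$ on $X\times\mathbb{R}_+$. By \eqref{shear}, as $x$ varies with $z^0$ fixed, $V$ changes like
\[
T^{p-\delta}(x_1+x_2t_1,\ x_1+x_2t_2,\ x_3)+O(T^{-2\delta}).
\]
Let $C$ be a level set of $z^0$, and $C'\subset C\cap\cA'$ a level set of $[V]_1$. Any given point is moved into $C'$ by a proportion $\lesssim T^{-3\delta}$ of the $x$. This can happen only for points in the set $C^+$ where $z^\tau$ is within $O(T^{-q})$ of $z^\tau(C)$. So the measure of $C'$ is $\lesssim T^{-3\delta}$ times that of $C^+$. The sets $C^+$ have bounded overlap and $\cA'$ is large. Therefore $[V]_1$ can be guessed from $z^0$ only with probability $\lesssim T^{-3\delta}$, which gives the first bound. The same argument with $q=p$ gives $\Ent([V]_2\mid z^0,[\chi]_1)\ge3\delta$. The last coordinate of $V$ contributes at most $\delta$ to this, so \eqref{smooth} follows.

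\emph{Three projections.} Put $s_{ij}=c_jW_I(t_i)$ and
\[
P_j=(\chi_i(s_{ij}))_{i\le k},\qquad Q_j=(\chi_i(s_{ij}),\chi_i'(s_{ij}))_{i\le k}.
\]
By \eqref{shear}, the points $(z_i^\tau h(s_{ij})a(T^{-\delta}))_i$ lie in $\lesssim T^e$ balls of radius $T^{-p}$. Right multiplication by $a(T^{-\delta})$ scales the upper right, diagonal and lower left directions by $T^\delta$, $1$ and $T^{-\delta}$. So each ball determines $z^0$, $[Q_j]_1$ and $[P_j]_2$ up to $O(1)$ choices. Thus
\begin{equation}\label{ebound}
e\ge H_0+\Ent([Q_j]_1\mid z^0)+\Ent([P_j]_2\mid z^0,[\chi]_1).
\end{equation}

Let $\chi^I=(\chi_i)_{i\notin I}$. For $i\notin I$ the three numbers $s_{ij}$ have large pairwise distances, while $s_{ij}=0$ for $i\in I$. So each $P_j$ contains $U$, and together they determine $\chi^I$, with a loss of precision $T^{o(1)}$. Conditionally on $z^0$ and $[\chi]_1$, we get
\[
\sum_j\Ent([P_j]_2)\ge3\Ent([U]_2)+\Ent([\chi^I]_2\mid[U]_2)\ge4\delta+\Ent([\chi^I]_2).
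\]
Next, the vector $R_{jj'}=(\chi_i(s_{ij})+\frac12(s_{ij'}-s_{ij})\chi_i'(s_{ij}))_{i}$ is symmetric in $j$ and $j'$. Hence each $Q_j$ determines two of $R_{12},R_{13},R_{23}$. All three determine $\chi^I$, the relevant determinant being of Vandermonde type. Each $Q_j$ also contains $V$. Conditionally on $z^0$, Shearer's inequality \cite{CGFS} gives
\[
\sum_j\Ent([Q_j]_1)\ge3\Ent([V]_1)+2\Ent([\chi^I]_1\mid[V]_1)\ge3\delta+2\Ent([\chi^I]_1).
\]
By Shearer's inequality again, the conditional entropy of $[\chi^I]_j$ is, on average over $I$, at least $b$ times that of $[\chi]_j$. Summing \eqref{ebound} over $j$ and averaging over $I$, we find
\[
3e\ge3H_0+2b(H_1-H_0)+b(H_2-H_1)+7\delta.
\]
Now apply \eqref{Hj}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
Consider the random walk that starts at $w$ and has steps $-\delta,0,\delta$ with probabilities $\frac{3-2b}3,\frac b3,\frac b3$. Run it for $n=\lfloor(\tau-3w)/\delta\rfloor$ steps. Its total drift is at most $2/k\le w/4$ in size, and its variance is at most $\delta$. By Kolmogorov's inequality it stays in $[w/2,2w]$ with probability at least $1-16\delta/w^2$. Iterate Lemma \ref{step} along the walk, and use $\cH\ge0$ if it leaves this interval. This gives $\cH(w,\tau)\ge\frac73n\delta(1-16\delta/w^2)$. Let $\delta\to0$.
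\end{proof}

\section{Predicting Sparse Orbits}
Let $M=T^{\kappa+o(1)}$ with $0<\kappa<1/3$, and put $S=h(M)$. For a measurable map $\Phi$ from $X$ to the unit ball of a real Hilbert space, let
\[
\Phi^L(y)=(\Phi(yS^l))_{l\in[L]},\qquad\langle v,v'\rangle=\E_{l\in[L]}\langle v(l),v'(l)\rangle.
\]
The \emph{rate} $\rho(\Phi,L)$ is the least $\rho\ge0$ for which there is a set $\mathcal{C}$ of $\lesssim T^\rho$ vectors of norm at most $1$ such that
\[
\int\max_{v\in\mathcal{C}}|\langle v,\Phi^L\rangle|\,d\mu_X\quad\text{is large.}
\]
Equivalently, there is a function $Z$ on $X$ with $\lesssim T^\rho$ values such that $\E[\Phi^L\mid Z]$ has large $L^2$ norm. The rate is non-decreasing in $L$, as one sees by restricting to a suitable subinterval and using the invariance of $\mu_X$.

\begin{theorem}\label{rate}
If $\|f\|\le1$, $\int f\,d\mu_X=0$ and $\lambda>0$, then $\rho(f,T^\lambda)\ge\frac73\kappa$.
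\end{theorem}

A \emph{label} is a measurable function $\omega$ from a subset of $X$ to a finite set. Any statement about $\omega(y)$ includes the assertion that $y$ lies in the domain. The label is \emph{$L$-local} if it takes $\lesssim1$ values on each Bowen ball for time $ML$, uniformly. We regard a label as a map $\Phi$ by sending its values to orthonormal vectors, and points outside its domain to $0$.

The first lemma shows that a weak prediction contains a part which depends only on the Bowen ball.

\begin{lemma}\label{extract}
Let $L_1\le T$, let $L_2/L_1$ be negligible, and let $\Phi$ be $f$ or an $L_2$-local label. Suppose $Z$ has $T^{O(1)}$ values and $\E[\Phi^{L_1}\mid Z]$ has large norm. Then there are an $L_2$-local label $\zeta$ with values in the closed convex hull of $\Phi^{L_2}(X)$, a large $\eta$ and a function $u$ such that
\begin{enumerate}
\item $\langle\zeta(y),\Phi^{L_2}(y)\rangle\ge\eta$ on the domain of $\zeta$;
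\item $\zeta(yS^n)=u(n,Z(y))$ for a large set of $(y,n)\in X\times[L_1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Theta(y,n)=\Phi^{L_2}(yS^n)$. Then $\E[\Theta\mid n,Z]$ has large norm. Among the functions $W$ of $(n,Z)$ for which $u=\E[\Theta\mid W]$ has large norm, choose one whose number of values has the least exponent. Write $\E\langle u,\Theta\rangle=\E\|u\|^2=4\eta$. The event $\cA=\{\langle u,\Theta\rangle\ge2\eta\}$ has probability at least $2\eta$.

Take a maximal $c\eta/(ML_2)$-separated subset of $X$, with $c$ small. Partition the points $y$ into cells according to the element nearest to $ya(ML_2)$. A Bowen ball for time $ML_2$ meets $O(\eta^{-3})$ cells. For each cell $C$ there is a vector $\Psi_C$ of norm $\lesssim1$ with
\[
\langle u,\Psi_C\rangle\ge\eta\quad\text{on }\cA\cap\{yS^n\in C\}.
\]
If $\Phi=f$, take the value of $f^{L_2}$ at a point of $C$. If $\Phi$ is a label, let $\Psi_C(l)$ be the sum of the distinct values of $\Phi$ on $CS^l$, and note that $u$ has non-negative coordinates.

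Condition on $\cA$, and let $u'$ be a copy of $u$ that is independent of $u$ given the cell of $yS^n$. By the last display, $\E\langle u,u'\rangle\ge2\eta'$ for some large $\eta'$. Call two values of $u$ adjacent if their inner product is at least $\eta'$, allowing loops. Then $u$ and $u'$ are adjacent with conditional probability at least $\eta'$.

Let $D\ge1$ be maximal such that $\deg u\ge D$ has unconditional probability at least $\eta\eta'$. A random choice gives a set, containing a proportion $O(D^{-1}\log T)$ of the values, in which every value of degree at least $D$ has a neighbour. Let $W'$ be such a neighbour of $u$, or $0$ if there is none. It is a function of $W$, so $\E\langle W',\Theta\rangle=\E\langle W',u\rangle\ge\eta\eta'^2$. The minimality of $W$ forces $D\lesssim1$.

Given $\cA$, with probability at least $\eta'/2$ the value $u'$ is adjacent to $u$ and has degree at most $D$. So a random neighbour of $u'$ equals $u$ with probability at least $\eta'/(2D)$. Hence some function $\zeta$ of the cell equals $u$ on a large subset of $\cA$. Restrict $\zeta$ to the set on which (1) holds.
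\end{proof}

The second lemma spreads a prediction from $y$ to a window $yh([0,2T^w])$. Its cost tends to zero with $w$, and the remaining uncertainty has an exponent much smaller than $w$.

\begin{lemma}\label{spread}
Let $w<\kappa$ be small, $K=\lfloor T^w\rfloor$, $\lambda\le1$ and $\lambda'=\lambda-w^{1/10}>0$. Let $\omega$ be an $L_0$-local label with $L_0\le T^{\lambda'}$ and
\[
\rho':=\rho(\omega,T^\lambda)+5w^{1/10}<1.
\]
Then there are an $L_0$-local label $\omega'$ with $\rho(\omega',T^{\lambda'})\le\rho'$, a number $d\in[1,2]$, a large $\eta$, and lists $\cL(v,s)$ of at most $T^{3w^{8/5}}$ values of $\omega$, with the following property. For each $y$ in the domain of $\omega'$,
\begin{equation}\label{list}
\omega(yh(ds))\in\cL(\omega'(y),s)\quad\text{for at least $\eta K$ values }s\in[K].
\end{equation}
\end{lemma}
\begin{proof}
Put $\Delta=2w^{9/10}$ and $q=\lceil w^{-4/5}\rceil$, so that $2q\Delta\le5w^{1/10}$.

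\emph{Step 1: two slopes.} By the pigeonhole principle there are lengths $L_2$ and $L_1=KL_2$ between $T^{\lambda'}$ and $T^\lambda$ whose rates $\rho_j=\rho(\omega,L_j)$ satisfy $\rho_1-\rho_2<\Delta$. Let $Z$ realize $\rho_1$, and take $\zeta$ and $u$ from Lemma \ref{extract}.

Call $(n,v)$ crowded if $u(n,\cdot)$ sends more than $T^\Delta$ values of $Z$ to $v$. For each $n$ there are $\lesssim T^{\rho_1-\Delta}$ such $v$. Since $\rho_1-\Delta<\rho_2$, the set on which $\zeta$ takes one of them is negligible, uniformly in $n$. So the set
\[
\cA=\{(z,n):\zeta(z)=u(n,Z(zS^{-n})),\ (n,\zeta(z))\text{ is not crowded}\}
\]
is large. On each segment $\{za(1+\sigma/M):0\le\sigma\le1/(4L_2)\}$, the label $\zeta$ takes $\lesssim1$ values. By Cauchy--Schwarz along these segments and the invariance of $\mu_X$, there is $g=a(1+\sigma/M)$, with $1/L_2\lesssim\sigma\le1/(4L_2)$, such that
\[
\cA'=\{(z,n)\in\cA:(zg,n)\in\cA,\ \zeta(zg)=\zeta(z)\}
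\]
is large.

\emph{Step 2: pinning the crossings.} For $y\in X$, $b\in[2L_1]$ and $b'\in[L_1]$ put
\[
Z_b=Z(yh(\sigma b)),\qquad Z'_{b'}=Z(yh(\sigma b')g).
\]
Join $b$ to $b'$ if $n=b-b'$ lies in $[L_1]$ and $(z,n)\in\cA'$, where $z=yh(\sigma b)S^n$. The density of this bipartite graph is large on average over $y$. Since $zgS^{-n}=yh(\sigma b')g$, each edge satisfies
\begin{equation}\label{cross}
u(n,Z_b)=u(n,Z'_{b'})=\zeta(z),
\end{equation}
and this value is not crowded. By H\"older's inequality there is a large set of $(y,b_0,b,b_1',\dots,b'_{q+1})$ for which both $b_0$ and $b$ are joined to every $b_j'$.

For such a tuple let $\mathcal{Z}_i$ be the set of values $x$ of $Z$ with
\[
u(b-b_j',x)=u(b-b_j',Z'_{b_j'})\qquad(1\le j\le i).
\]
These sets decrease with $i$ and contain $Z_b$, and $|\mathcal{Z}_1|\le T^\Delta$. So $|\mathcal{Z}_{i+1}|\ge T^{-\Delta/q}|\mathcal{Z}_i|$ for some $1\le i\le q$. Fix $i$, $b_0$, $b_1',\dots,b_i'$ and $n=b-b'_{i+1}$ so that a large set of $(y,b)$ remains.

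On this set, $Y=(Z_{b_0},Z'_{b_1'},\dots,Z'_{b_i'})$ takes $\lesssim T^{\rho_1+q\Delta}$ values, by \eqref{cross} for the edges at $b_0$. The pair $(Y,b)$ determines $\mathcal{Z}_i$. By \eqref{cross}, $u(n,\cdot)$ takes the value $\zeta(yS^nh(\sigma b))$ on a proportion at least $T^{-\Delta/q}$ of $\mathcal{Z}_i$. So this value lies in a list of size at most $T^{\Delta/q}$ determined by $(Y,b)$.

Restrict to a suitable progression $b=b_*+\lceil1/\sigma\rceil s$, where $0\le b_*<\lceil1/\sigma\rceil$. Put $d=\sigma\lceil1/\sigma\rceil$, and rename $yS^nh(\sigma b_*)$ as $y$. Then, for a large set of $(y,s)\in X\times[K]$, the vector $\zeta(yh(ds))$ lies in a list of size at most $T^{\Delta/q}$ determined by $(Y(y),s)$.

\emph{Step 3: the new label.} Each entry of a value of $\zeta$ is a sub-probability vector on the values of $\omega$. With $\eta$ from Lemma \ref{extract}, it has at most $2/\eta$ coordinates of size at least $\eta/2$. So we can replace each vector in a list by at most $2/\eta$ words of length $L_2$ that together contain all these symbols. By Lemma \ref{extract}(1), we get words $W_{y,s}$, taken from lists of size $\lesssim T^{\Delta/q}$ determined by $(Y(y),s)$, such that
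\[
W_{y,s}(l)=\omega(yS^lh(ds))
\]
for a large set of $(y,l,s)$. Put $p=q^2$. By H\"older's inequality this identity holds simultaneously for $s=s_1,\dots,s_p$ on a large set of $(y,l,s_1,\dots,s_p)$.

For fixed $s_1,\dots,s_p$, the tuple $(W_{y,s_j})_{j\le p}$ takes $\lesssim T^{\rho_1+2q\Delta}\le T^{\rho'}$ values. Let $\omega_i(z)=(\omega(zh(ds_j)))_{j\le i}$, and let $\pi_i(z)$ be the measure of the level set of $\omega_i$ through $z$, with $\pi_0=1$. On our large set, $\omega_p(yS^l)$ takes at most $T^2$ values. So we may assume $\pi_p(yS^l)\ge T^{-3}$, after removing a set of measure at most $1/T$. Then $\pi_{i+1}\ge T^{-3/p}\pi_i$ at $yS^l$ for some $0\le i<p$. Fix $i$ and $s_1,\dots,s_i$ so that a large set of $(y,l,s_{i+1})$ remains.

Let $\cL(v,s)$ consist of the values that $\omega(zh(ds))$ takes with conditional probability at least $T^{-3/p}$, given $\omega_i(z)=v$. Let $\omega'$ be the restriction of $\omega_i$ to the points satisfying \eqref{list}. For a suitable large $\eta$, we have $\omega'(yS^l)=(W_{y,s_j}(l))_{j\le i}$ for a large set of $(y,l)$. Hence $\rho(\omega',T^{\lambda'})\le\rho(\omega',L_2)\le\rho'$. Finally $\omega'$ is $L_0$-local, because $i$ is bounded and $ds_j\ll M$.
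\end{proof}

One application of Lemma \ref{spread} would locate only a polynomially small proportion of the points $yS^l$, which is too few for Proposition \ref{entropy}. We therefore use many nested windows. The proportion is then governed by the smallest window, and the resolution by the biggest.

\begin{proof}[Proof of Theorem \ref{rate}]
We may assume $\lambda\le1/2$ and $\rho:=\rho(f,T^\lambda)<7/9$. Let $w$ be small in terms of $\Gamma$, $\kappa$ and $\lambda$. Put $L_0=T^{\lambda/2}$, $w_1=w$ and
\[
w_{j+1}=w_j^{3/2},\qquad K_j=\lfloor T^{w_j}\rfloor,\qquad J_j=T^{3w_j^{8/5}},\qquad A_j=T^{200w_{j+1}}.
\]
Fix a depth $D\ge2$. Lemma \ref{extract} gives an $L_0$-local label $\omega_{D+1}$ with values in $[-1,1]^{L_0}$, such that $\rho(\omega_{D+1},T^\lambda)\le\rho$ and $\langle\omega_{D+1}(y),f^{L_0}(y)\rangle\ge\eta$ on its domain. Apply Lemma \ref{spread} with $w_D,\dots,w_1$ in turn. This is possible since $\sum w_j^{1/10}\le2w^{1/10}$. We obtain labels $\omega_D,\dots,\omega_1$, lists $\cL_j$ and steps $d_j$, with a common large $\eta$. As $\rho(\omega_1,1)\le\rho+10w^{1/10}$, there is a large subset $\mathcal{G}$ of the domain of $\omega_1$ on which $\omega_1$ takes $\lesssim T^{\rho+10w^{1/10}}$ values.

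\emph{Turning labels into functions.} Fix a smooth $\psi:\mathbb{R}\to[0,1]$ that is $0$ below $\frac12$ and $1$ above $1$. Put $\vartheta_D=\eta^3/(2J_D)$ and $\vartheta_j=\eta\vartheta_{j+1}/2$, so that all $\vartheta_j\gtrsim1/J_D$. For $l,l'\in[L_0]$, which we suppress in the notation, and for each value $v$ of $\omega_j$, define functions on $X\times X$ by
\begin{gather*}
g_{D+1}^v(z,z')=v(l)v(l')f(z)f(z'),\\
\gamma_{D,s}^v=\frac1{J_D}\sum_{v'\in\cL_D(v,s)}g_{D+1}^{v'},\qquad\gamma_{j,s}^v=\psi\Big(\sum_{v'\in\cL_j(v,s)}g_{j+1}^{v'}\Big)\quad(j<D),\\
G_j^v(z,z')=\vartheta_j^{-1}\E_{s\in[K_j]}\gamma_{j,s}^v(zh(d_js),z'h(d_js)),\qquad g_j^v=\psi(G_j^v).
\end{gather*}
We show by downward induction that for $j\le D$:
\begin{enumerate}
\item[(a)] if $\omega_j(y)=v$, then $G_j^v(yS^l,yS^{l'})\ge1$ for a proportion at least $\vartheta_j$ of the pairs $(l,l')$;
\item[(b)] $\|\vartheta_j^{-1}\gamma_{j,s}^v\|\le A_j$, and $\int\vartheta_j^{-1}\gamma_{j,s}^v(z,z')\,dz\le\frac18$ for all $z'$;
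\item[(c)] $\|G_j^v\|\le K_j^9$, $\|g_j^v\|\le K_j^{40}$, and $\int g_j^v(z,z')\,dz\le K_j^{-c_0/30}$ for all $z'$.
\end{enumerate}
For (a), note that $\E_{l,l'}g_{D+1}^v(yS^l,yS^{l'})=\langle v,f^{L_0}(y)\rangle^2\ge0$. By \eqref{list}, and by (a) at level $j+1$ when $j<D$, the average of $\vartheta_jG_j^v$ over $l,l'$ is at least $2\vartheta_j$. Since $\vartheta_jG_j^v\le1$, (a) follows.

For $j=D$, (b) is clear because $\int f\,d\mu_X=0$. For $j<D$ use (c) at level $j+1$. The norm is $\lesssim J_DJ_j^4K_{j+1}^{160}$, and the integral is $\lesssim J_DJ_jK_{j+1}^{-c_0/30}$. Both are acceptable, as $w_j^{8/5}/w_{j+1}\le w^{1/10}$.

For (c), \eqref{ad} gives $\|G_j^v\|\ll A_jK_j^8$, which implies both norm bounds. Lemma \ref{window} with $Q\asymp K_j^{1/10}$ bounds the measure of $\{z:G_j^v(z,z')\ge\frac12\}$ by $O(A_jK_j^{-c_0/20})$. This completes the induction.

\emph{Locating the points.} Apply Lemma \ref{window} at level $1$ with $Q\asymp A_1^{4/c_0}$, so that $\mu_X(\mathcal{E})\ll1/A_1$. Let $k$ be the least even integer with $k\ge8/w$. Consider the tuples $(y,l',l_1,\dots,l_k)$ with $y\in\mathcal{G}$ for which the inequality in (a), with $j=1$, holds at every pair $(l_i,l')$. By H\"older's inequality they have measure $\gtrsim J_D^{-k}$.

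Given $c>0$, take $D$ so big that $3kw_D^{8/5}<\min(c,w_2)$. We may then discard the tuples for which some $yS^{l_i}$ lies in $\mathcal{E}$, or $\hgt(yS^{l'})>K_1$, or two of the $l_i$ are closer than $T^{-c}L_0$. Fix $l'$ and the $l_i$ so that a set $\mathcal{G}'$ of points $y$ remains with $\mu_X(\mathcal{G}')\ge T^{-c}$.

Partition $\mathcal{G}'$ according to $\omega_1(y)$ and the position of $yS^{l'}$ up to distance $K_1^{-10}$. This gives $\lesssim T^{\rho+O(w^{1/10})}$ classes. By (c), replacing $yS^{l'}$ by one fixed point per class changes $G_1^v$ by $o(1)$. So by Lemma \ref{window}, within a class each $yS^{l_i}$ lies in one of $T^{O(w^{3/2})}$ Bowen balls for time $K_1$. Since $kw^{3/2}\ll w^{1/2}$, the points
\[
(yS^{l_i}a(K_1))_{i\le k},\qquad y\in\mathcal{G}',
\]
lie in $T^{\rho+O(w^{1/10})}$ balls of radius $T^{-w}$. The constant in this exponent depends only on $\Gamma$.

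By the diagonal argument we may let $c\to0$. Then $\mathcal{G}'$ is large, and the numbers $t_i=l_i/L_0$ have large pairwise distances. For $\tau=\kappa+\lambda/2-w$ we have
\[
z_i^\tau(ya(ML_0),u)=yS^{l_i}a(K_1)a(uT^{o(1)}).
\]
Specifying $u$ to precision $T^{-w}$ costs a factor $T^w$. Hence $\cH(w,\tau)\le\rho+O(w^{1/10})$. Proposition \ref{entropy} now gives $\rho\ge\frac73\kappa-O(w^{1/10})$. Let $w\to0$.
\end{proof}

\section{Bilinear Sums}
Suppose Theorem \ref{bilinear} fails for some $\eps$. Then there is a sequence $T\to\infty$, with data $\xi,f,\alpha_m,\beta_n$ depending on $T$, for which the sum is $\gtrsim T$ in absolute value. We may take the coefficients real.

Split the range of $m$ into intervals $[M,(1+\eta)M)$, with $\eta=T^{-o(1)}$ sufficiently small. On each we can replace the condition $n\le T/m$ by $n<N:=\lfloor T/M\rfloor$, and the point $\xi h(mn)$ by
\[
y_{m,n}=\xi h(mn)a(m/M)=\xi a(m/M)S^n,\qquad S=h(M).
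\]
The total error is $O(\eta T\log T)$. So there is $M$ with $T^\eps\le M\le r^{1/3}T^{-\eps}$ such that
\begin{equation}\label{assume}
\E_m\big|\E_n\beta_nf(y_{m,n})\big|\quad\text{is large.}
\end{equation}
From now on $M\le m<2M$ and $n\in[N]$, and undefined coefficients are $0$. Write $M=T^{\kappa+o(1)}$, and put $L=T^{\eps/20}$ and $H=ML$. Then $\eps\le\kappa<1/3$ and $H^3\le rT^{-2\eps}$.

The next lemma says that the points $y_{m,n}$ are typical at the scale of Bowen balls for time $H$. This is where the exponent $1/3$ enters.

\begin{lemma}\label{typical}
Let $0\le b\lesssim1$ and $|\nabla_Hb|\lesssim1$. If $\int b\,d\mu_X$ is negligible, then so is $\E_{m,n}b(y_{m,n})$.
\end{lemma}
\begin{proof}
By positivity it suffices to bound $\E_m\E_{n_0\in[N]}\E_{n\in[2N]}b(y_{m,-n_0}S^n)$. Take powers of two $Q\asymp T^{\eps/10}$ and $\Xi_0\asymp1/M$. The function $b-\Pi_Qb$ is uniformly negligible.

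Consider the piece $(\Pi_\Xi-\Pi_{\Xi/2})b$ with $\Xi_0<\Xi\le Q$. We have
\[
y_{m,-n_0}a(2MN)=\xi a(2MN)\cdot a(m/M)h(-n_0/(2N)).
\]
The group elements after the dot are bounded and $\gg1/N$-separated. By \eqref{count}, these $\asymp T$ points have overlap $O(T/r)$ at radius $O(1/N)$. By Corollary \ref{moment} and H\"older's inequality, the piece contributes $\lesssim(Q^3H^3/r)^{1/6}$, which is negligible.

It remains to treat $\Pi_{\Xi_0}b$. Up to a negligible error, its contribution is bounded by a constant times $\max_m\E_{|t|\le4T}b(yh(t))$, where $y=y_{m,0}$. The gradient bound gives $b(z)^4\lesssim\E_{g\in\B(H)}b(zg)$. Let $\varphi$ be the density of the random point $yh(t)g$. By the inequalities of H\"older and Cauchy--Schwarz, it is enough to show $\int\varphi^2\,d\mu_X\ll1$. Unfolding,
\[
\int\varphi^2\,d\mu_X\ll\frac{H^3}{T^2}\sum_{\gamma\in\Gamma_y}\operatorname{Leb}\{|t|,|t'|\le4T:h(-t)\gamma h(t')\in\B(H)\B(H)^{-1}\}.
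\]
Suppose $\gamma$ contributes, and let $c$ be its lower left entry. Then $c\ll H^{-2}$, and $a(T)^{-1}\gamma a(T)$ has norm $\ll q:=1+|c|T$. The upper left entry of $h(-t)\gamma h(t')$ confines $t$ to a set of measure $O(\min(T,1/(H|c|)))$. The upper right entry then confines $t'$ to a set of measure $O(1)$. Apply \eqref{count} at the point $ya(T)$, of height $\asymp T/r$. The sum over $\gamma$ is
\[
\ll\frac{T^2}r+\sum_{\text{dyadic }q\ll T/H^2}\Big(q^2+\frac{qT}r\Big)\frac T{Hq}\ll\frac{T^2}{H^3}+\frac{T^2\log T}r\ll\frac{T^2}{H^3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}]
We derive a contradiction from \eqref{assume}. Let $Q\asymp L^{1/10}$ be a power of two, and put $\Pi=\Pi_Q-\Pi_{1/Q}$. We have $|f-\Pi f|\ll1/Q+|\Pi_{1/Q}f|$. By \eqref{low} and Lemma \ref{typical}, we may replace $f$ by $\Pi f$ in \eqref{assume}. Set
\[
g_n(y)=\E_{l\in[L]}\beta_{n+l}f(yS^l),
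\]
so that $|\nabla_Hg_n|\ll1$. Shifting $n$ shows that
\[
\eta:=\E_m|\E_n\Pi g_n(y_{m,n})|\quad\text{is large.}
\]

Let $\eta'=c\eta$ with $c$ a small constant, and let $X_n=\{|g_n|\ge\eta'\}$. Select sets $X_n$ one at a time, as long as the new set adds measure at least $M^{-2}L^{-4}$ to the union. Call the final union $X'$, and let $g^*$ be the maximum of the selected $|g_n|$, or $0$ if there are none. At most $M^2L^4$ sets are selected, and $2\kappa+\eps/5<\frac73\kappa$. By Theorem \ref{rate}, $\int g^*\,d\mu_X$ is negligible.

Write $g_n=g_n'+g_n''$, where $g_n''$ is $g_n$ truncated at the levels $\pm(\eta'+g^*/\eta')$. Then $|\Pi g_n''|\le O(\eta')+b$, where $b$ is the convolution of $g^*/\eta'$ with the absolute value of the kernel of $\Pi$. Lemma \ref{typical} applies to $b$. So the $g_n''$ contribute at most $\eta/2$ if $c$ is small enough.

The function $g_n'$ vanishes outside $X_n\setminus X'$ and satisfies $|\nabla_Hg_n'|\lesssim1$. Thus $\|g_n'\|_H^6\lesssim M^{-2}L^{-4}$. We claim that the points $y_{m,0}a(MN)=\xi a(MN)a(m/M)$ have overlap $O(1)$ at radius $O(Q/T)$. If $\xi a(MN)$ has bounded height, this follows from \eqref{count}. Otherwise a coincidence gives a unipotent element $a(m/m')+O(Q/T)$ of the stabilizer. Taking traces, $(m-m')^2\ll M^2Q/T$, so $m=m'$. The element is then trivial, because $Q/T$ is far below the injectivity radius.

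Now Corollary \ref{moment}, applied to each dyadic piece of $\Pi$, gives
\[
\E_m|\E_n\Pi g_n'(y_{m,n})|^6\lesssim\frac1M\cdot\frac{Q^3H^3}{M^2L^4}=\frac{Q^3}L.
\]
This is negligible, which contradicts the definition of $\eta$.
\end{proof}

\section{Equidistribution of $\nu$}
For deep cusp excursions we use Streck's approximation by closed horocycles \cite[Lemma 1.3]{St}. It states that for $K\le T$ and $\delta',\eta\in(0,1)$, all $t_0\in[0,T]$ outside a set of measure $O(K^2/\delta'+\eta T)$ have the following property. There is a periodic point $\xi'$, of period $P$ with $\eta^2r\ll P\ll r$, such that $d_X(\xi h(t_0+t),\xi'h(t))\ll\delta'$ for $0\le t\le K$.

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{graham} we may assume that $\int f\,d\mu_X=0$ and that $r$ exceeds any given constant. Case (i) is then contained in case (ii) with a suitable $\eps$. In case (ii), restrict $u_{s,s'}$ in \eqref{perron} to integers with all prime factors at most $R$, which does not change $\lambda_R$. Proposition \ref{mult} with $z=R$ gives
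\[
\sum_{n\le T}\nu(n)f(\xi h(n))\ll T^{1-\delta}\log R,
\]
which suffices.

In case (iii), take $\eps$ small in terms of $c_0$ and $1/7-\theta$. By case (ii) we may assume $r<R^3T^\eps$. Put $K=T^{1/2-\eps}$, and fix a smooth $W\ge0$ supported in $[0,1]$ with integral $1$. By Lemma \ref{nuhat}, our sum equals $\int_0^TI(t_0)\,dt_0+O(K)$, where
\[
I(t_0)=\frac1K\sum_nW\Big(\frac{n-t_0}K\Big)\nu(n)f(\xi h(n))\ll1.
\]
Apply the approximation with $\delta'=T^{-\eps}$ and $\eta=r^{-1/4}$. The exceptional $t_0$ are acceptable. For the others $r^{1/2}\ll P\ll r$, so it suffices to prove $I(t_0)\ll P^{-\eps}$.

Expanding $\Pi_{P^\eps}f$ on the closed horocycle, we get for $t_0\le t\le t_0+K$
\[
f(\xi h(t))=\sum_{|k|\le2P^{1+\eps}}f_k\,e(kt/P)+O(P^{-\eps}),\qquad\sum_k|f_k|^2\ll1.
\]
The point $\xi'a(P)$ has period $1$ and hence bounded height. So \eqref{twisted} gives $f_k\ll P^{-c_0}$. Put $\Delta=T^\eps/K$. By Lemma \ref{nuhat} and Poisson summation,
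\[
I(t_0)\ll P^{-\eps}+\sum_{\text{dyadic }Q\le R^2}Q^{\eps-1}\Sigma_Q.
\]
Here $\Sigma_Q$ is the sum of $|f_k|$ over the pairs $(k,b/q)$ with $b/q$ reduced, $Q\le q<2Q$ and $|b/q-k/P|\le\Delta$. Each $k$ occurs in $O(1+Q^2\Delta)$ pairs.

If $Q\ge P^{0.55}$, use $\Sigma_Q\ll(1+Q^2\Delta)P^{(1+\eps)/2}$. These $Q$ contribute
\[
\ll P^{-0.04}+T^{7\theta/2-1/2+O(\eps)}\ll P^{-\eps},
\]
because $\theta<1/7$.

If $Q<P^{0.55}$, then $Q^2\Delta\ll1$. There are $O(QP^\eps)$ choices of $b$, and for each of them $kq=bP+O(QP\Delta)$. By the divisor bound, the number of pairs is $\mathcal{N}\ll P^{2\eps}Q(1+QP\Delta)$. Therefore
\[
\Sigma_Q\ll\min(P^{-c_0}\mathcal{N},\mathcal{N}^{1/2})\ll P^{2\eps}Q\big(P^{-c_0}+(P\Delta)^{1/2}\big).
\]
Since $P\Delta\ll T^{-1/20}$, these $Q$ also contribute $O(P^{-\eps})$.
\end{proof}

\end{document}
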